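\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Tr}{Tr}
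\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Cohomology of character stacks for reductive groups:\\ reduction to the generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected complex reductive group. We consider the stack of $G$-local systems on a closed or punctured Riemann surface, with arbitrary semisimple local monodromies. We express its compactly supported cohomology, as a mixed Hodge structure, in terms of generic character varieties of the Levi subgroups of $G$ with one additional puncture.

The main step is to show that the cohomology of these generic varieties extends to a variation of mixed Hodge structure over the whole torus of eigenvalues at the new puncture.

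When one local monodromy is strongly regular, we also obtain a formula for the ordinary cohomology of the singular stack. For $\GL_n$, our results imply that Scognamiglio's conjecture on non-generic character stacks is equivalent to the conjecture of Hausel, Letellier and Rodriguez-Villegas on generic ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, let $\Sigma$ be a compact Riemann surface of genus $g\ge0$ with $k\ge0$ marked points, and let $\cC=(\cC_1,\dots,\cC_k)$ be semisimple conjugacy classes of $G$. Put
\[
X=G^{2g}\times\cC_1\times\dots\times\cC_k,\qquad
\Phi(a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_k)=\prod_{i=1}^g[a_i,b_i]\prod_{j=1}^kx_j,
\]
and $Z=\Phi^{-1}(1)$. The \emph{character stack}
\[
\cM_\cC=[Z/G]
\]
parametrizes $G$-local systems on the punctured surface with monodromy in $\cC_j$ around the $j$-th point. For $k=0$ it is the stack of all $G$-local systems on $\Sigma$.

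Cohomology is taken with rational coefficients. The mixed Poincar\'e series of a quotient stack $\mathcal X$ is
\[
H_c(\mathcal X;q,t)=\sum_{i,m}\dim \Gr^W_mH^i_c(\mathcal X)\,q^{m/2}t^i,
\]
and $H(\mathcal X;q,t)$ is the same series for ordinary cohomology. We write $\LL=H^*_c(\mathbb A^1)$, whose series is $qt^2$.

\subsection{Review of known results}

When $\cC$ is generic, all the local systems are irreducible and the character variety $Z\git G$ is an orbifold. For $\GL_n$, Hausel, Letellier and Rodriguez-Villegas \cite{HRV,HLRV1} computed its E-polynomial and conjectured a formula for its mixed Poincar\'e polynomial. The Betti numbers were found by Schiffmann \cite{Sch} and Mellit \cite{Me1}. For general $G$ there are point counts \cite{KNWG}, and Su \cite{Su} has proved the $P=W$ identity. All these results concern generic monodromy.

In the non-generic case the stack is usually singular, and its cohomology is unbounded even after removing the centre. This is the situation of a closed surface. For $\GL_n$ on a closed surface, the E-series was computed in \cite{HRV} and the Poincar\'e series by Davison, Hennecart and Schlegel Mejia \cite{DHS}. A refinement with weights is conjectured in \cite{Da,DHS}. Scognamiglio \cite{Sc} computed the E-series for $\GL_n$ and all semisimple $\cC$. He conjectured a formula for the mixed Poincar\'e series and checked it for one family of rank two.

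For general $G$, Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP}, and Hennecart and Kinjo \cite{HK}, decompose the Borel--Moore homology of symplectic stacks into pieces induced from BPS cohomology. These pieces are defined through vanishing cycles, and the decomposition does not relate them to generic character varieties. Comparisons with smooth moduli spaces are known for sheaves on symplectic surfaces \cite{DHKSV} and for preprojective algebras \cite{DH}. They do not give the weights on a character stack, whose cohomology is not pure.

\subsection{Overview of the paper}

We show that, for every $G$, the non-generic case reduces to the generic one at the level of mixed Hodge structures.

We add a puncture with a flag, that is, we study $Y=\Phi^{-1}(B)$ for a Borel subgroup $B$, together with its map to the maximal torus $T$. In \S\ref{sec:flag} we stratify $Y$ and show that its equivariant homology is the sum of the homologies of the strata. In \S\ref{sec:locsys} we compute the homology of $Y$, twisted by a rank one local system from $T$, in a second way. Comparing the two answers shows that the cohomology of the open stratum is locally constant in the eigenvalues. In \S\ref{sec:main} we remove the flag by Springer theory and prove the main theorem. The last three sections treat the dependence on the eigenvalues, ordinary cohomology and two examples.

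Several ideas come from earlier work. Adding a puncture and taking a sign component is due to Mellit \cite{Me2} for generic $\GL_n$-character varieties, and an auxiliary puncture is used in \cite{Su} for generic $G$-character varieties. The analogue for quivers is in \cite{HLRV2,DH}. The use of an instability stratification follows \cite{AB,Ki} and, for Borel--Moore homology, \cite{HL2}. Induction maps and localization formulas like those of \S\ref{sec:main} appear in \cite{He,BDIKP}. Lemma \ref{lem:bend} adapts to surfaces a standard vanishing argument for character sheaves \cite{Lu1}. The proofs use neither non-abelian Hodge theory nor BPS sheaves.

\subsection{Main results}\label{ss:results}

Fix a Borel subgroup $B=TU$, and let $W$ be the Weyl group. Levi subgroups are always assumed to contain $T$. For a Levi subgroup $L$, let $L'$ be its derived group, $A_L$ its connected centre and $W_L$ its Weyl group, and put $\fa_L=X_*(A_L)\otimes\Q$.

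A \emph{Levi datum} $D=(L;D_1,\dots,D_k)$ consists of a Levi subgroup $L=L_D$ and of conjugacy classes $D_j\subseteq\cC_j\cap L$ of $L$. There are finitely many. The pair $(G;\cC)$ is one of them, and the others are called \emph{proper}. Put
\[
X_D=L^{2g}\times D_1\times\dots\times D_k\subseteq X .
\]
The set $\Phi(X_D)$ lies in a single coset of $L'$. The intersection $T_D$ of this coset with $T$ is a coset of the torus $T\cap L'$. We call $D$ \emph{resonant} if $1\in T_D$. The tuple $\cC$ is \emph{generic} if $(G;\cC)$ is resonant and no proper datum is. This is the condition of \cite{HLRV1,Su}.

The group $W$ permutes the Levi data. The stabilizer $W_D$ of $D$ contains $W_L$. It acts on the product of the positive roots of $L$, seen as a polynomial, through a character
\[
\sgn_L:W_D\to\{\pm1\}.
\]

We call $s\in T_D$ \emph{general} if its stabilizer in $W_L$ is trivial and $s\notin T_E$ for every proper Levi datum $E$ of $D$. The general elements form a dense open subset $T_D^\circ$. For $s\in T_D^\circ$, the quotient
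\[
N_{D,s}=(X_D\cap\Phi^{-1}(s))/T
\]
is the \emph{generic} $L$-character variety with $k+1$ punctures attached to $D_1,\dots,D_k$ and the class of $s^{-1}$. It is empty or an orbifold of dimension
\[
d_D=\dim X_D-\dim L-\dim T+2\dim A_L .
\]

\subsubsection{Mixed Hodge structure of character stacks}

\begin{theorem}\label{thm:locsys}
The groups $H^i_c(N_{D,s})$, $s\in T_D^\circ$, form a local system, which extends to a variation of mixed Hodge structure $\cV^i_D$ on the whole of $T_D$. Its monodromy is quasi-unipotent, and it is unipotent if $L=\GL_n$.
\end{theorem}

The group $W_D$ acts by conjugation on the family $N_{D,s}$, hence on the unique extension $\cV_D=\bigoplus_i\cV_D^i$. If $D$ is resonant, it therefore acts on the fibre $V_D$ of $\cV_D$ at $1$. As a graded vector space with a weight filtration, $V_D$ is $H^*_c(N_{D,s})$ for a general $s$ near $1$, and $W_D$ acts by monodromy. Put $v=\dim X-2\dim G$. The main result of the paper is the following.

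\begin{theorem}\label{thm:main}
For every $G$, $g$ and $\cC$ there is an isomorphism of graded mixed Hodge structures
\begin{equation}\label{eq:main}
H^*_c(\cM_\cC)\otimes\LL^{-v/2}\;\cong\;
\bigoplus_{D}\Bigl(V_D\otimes\LL^{-d_D/2}\otimes\Sym(\fa_L\otimes\LL^{-1})\otimes\sgn_L\Bigr)^{W_D},
\end{equation}
where $D$ runs over the resonant Levi data modulo $W$ and $L=L_D$.
\end{theorem}

Write $\Tr(w,V_D)$ for the trace of $w$ on $\Gr^WV_D$, graded by $q$ and $t$. Summing now over all resonant data, we get
\begin{equation}\label{eq:series}
\frac{H_c(\cM_\cC;q,t)}{(qt^2)^{v/2}}=\frac1{|W|}\sum_D\sum_{w\in W_D}
\frac{\sgn_L(w)\,\Tr(w,V_D)}{(qt^2)^{d_D/2}\det\bigl(1-(qt^2)^{-1}w\mid\fa_L\bigr)} .
\end{equation}

\begin{example}
For a closed surface, the Levi data are the Levi subgroups and all of them are resonant. The cohomology of the stack of $G$-local systems on $\Sigma$ is thus determined by the generic character varieties of the once-punctured surface.
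\end{example}

The isomorphism \eqref{eq:main} is dual to a sum of parabolic induction maps (Theorem \ref{thm:induction}). We call the summand with $L=G$ the \emph{primitive part}. It has an intrinsic description: for semisimple $G$, it is dual to the space of Borel--Moore classes killed by $H^i(BG)$ for all large $i$.

\subsubsection{Dependence on the eigenvalues}

\begin{theorem}\label{thm:indep}
Fix connected subgroups $H_1,\dots,H_k$ of $G$. Let $\cC_j$ be the class of $s_j\in T$. The mixed Poincar\'e series of the primitive part is locally constant on
\[
\{(s_1,\dots,s_k)\in T^k\mid C_G(s_j)=H_j\text{ for all }j,\ s_1\cdots s_k\in G'\}.
\]
For $G=\GL_n$ and $\prod_j\det s_j=1$, it depends only on $g$ and on the multiplicities of the eigenvalues of the $s_j$.
\end{theorem}

To state the consequence for general linear groups, take $k\ge1$ and fix, for each $j$, a finite list of distinct numbers $\gamma_{j,i}\in\C^*$. Let $\cH$ be the set of nonzero arrays $\beta=(\beta_{j,i})$ of natural numbers such that $|\beta|=\sum_i\beta_{j,i}$ is independent of $j$ and $\prod\gamma_{j,i}^{\beta_{j,i}}=1$. Let $\cM_\beta$ be the $\GL_{|\beta|}$-character stack where $\gamma_{j,i}$ has multiplicity $\beta_{j,i}$, and let $v(\beta)$ be the corresponding value of $v$. Choose a generic character variety $M_\beta^{\rm gen}$ with the same multiplicities, which is possible by \cite[Lemma 2.1.2]{HLRV1}, and put
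\[
\mathbb W_\beta(q,t)=(qt^2)^{-1-v(\beta)/2}H_c(M^{\rm gen}_\beta;q,t).
\]

\begin{cor}\label{cor:GL}
With $\Exp$ the plethystic exponential in $q,t,y$, we have
\[
1+\sum_{\alpha\in\cH}\frac{H_c(\cM_\alpha;q,-t)}{(qt^2)^{v(\alpha)/2}}\,y^\alpha
=\Exp\Bigl(\sum_{\beta\in\cH}\frac{qt^2\,\mathbb W_\beta(q,-t)}{qt^2-1}\,y^\beta\Bigr).
\]
\end{cor}

In the notation of \cite{Sc}, the conjecture of Hausel, Letellier and Rodriguez-Villegas reads $\mathbb W_\beta(q,-t)=\mathbb H_\beta(t\sqrt q,1/\sqrt q)$. This substitution turns Corollary \ref{cor:GL} into \cite[Conjecture 1.3.5]{Sc}, so the two conjectures are equivalent. By \cite[Theorem 7.12]{Me1}, Scognamiglio's conjecture holds unconditionally at $q=1$.

\subsubsection{Ordinary cohomology}

As $\cM_\cC$ is singular, Theorem \ref{thm:main} does not determine its ordinary cohomology. For closed surfaces and rank two, the latter was computed in \cite{DWWW}. We treat all groups when one monodromy is strongly regular. Put
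\[
n_D=\tfrac12(\dim X-\dim X_D),\qquad c_D=n_D-\tfrac12(\dim G-\dim L_D).
\]

\begin{theorem}\label{thm:ordinary}
Let $s\in T$ have centralizer $T$, and let $\cM$ be the character stack attached to $\cC_1,\dots,\cC_k$ and the class of $s^{-1}$. Choose a general element $s_D\in T_D$ for each Levi datum $D$ of $\cC$. Then
\[
H(\cM;q,t)=\sum_{D\,:\,s\in T_D}\frac{(qt^2)^{c_D}\,H(N_{D,s_D};q,t)}{(1-qt^2)^{\dim A_{L_D}}}.
\]
\end{theorem}

\subsection{Final remark}

These theorems reduce the non-generic case to the generic one. They do not compute the mixed Hodge numbers of generic character varieties, and in particular they do not prove the conjecture of \cite{HLRV1}. The decomposition \eqref{eq:main} has the shape of those in \cite{BDIKP,HK}, with the primitive part in the role of BPS cohomology tensored with the cohomology of $BA_G$. We do not need a comparison of the two constructions.

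\section{Preliminaries and notations}

Put $B_L=B\cap L$ and $U_L=U\cap L$. Every object attached to $(G,B,\cC)$ has an analogue for $(L,B_L,D)$, which we mark with the subscript $D$. The unipotent radical of a parabolic subgroup $P$ is $U_P$.

A Levi subgroup is \emph{standard} if it is a Levi factor of a parabolic subgroup containing $B$. For every $L$ there is $w\in W$ such that $L_0=w^{-1}Lw$ is standard and $wB_{L_0}w^{-1}=B_L$. We say that $w$ \emph{standardizes} $L$.

\subsection{Levi data and attracting sets}

Fix a nondegenerate invariant symmetric form on $\fg$. For $x\in X$, let $\fg_x$ be the Lie algebra of its stabilizer. The map $\Phi$ is a group-valued moment map, so by \cite[Proposition 4.1]{AMM} the image of its differential, translated to $\fg$, is
\begin{equation}\label{eq:diff}
\operatorname{im}d\Phi_x=\fg_x^\perp .
\end{equation}

The connected components of $X^{A_L}$ are the $X_D$ with $L_D=L$. Let $P$ be a parabolic subgroup with Levi factor $L$, and put $X^P=X\cap P^{2g+k}$. Since the $\cC_j$ are closed, $X^P$ is the attracting set of any cocharacter of $A_L$ defining $P$. By the Bia{\l}ynicki-Birula theorem it is a disjoint union of affine bundles
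\[
p:X_D^P\to X_D .
\]
The form on $\fg$ is nondegenerate on centralizers of semisimple elements, so it induces an invariant nondegenerate form on the tangent bundle of $X$. Along $X_D$, the subbundles with opposite $A_L$-weights are therefore dual. In particular $p$ has rank $n_D$. Let $e_D^P\in H^*_L(X_D)$ be the Euler class of the normal bundle of $X_D$ in $X_D^P$.

\begin{lemma}\label{lem:euler}
If $P$ and $Q$ have Levi factor $L$, then $e_D^{Q}=\pm e_D^P$. If $D$ is resonant, then $e^P_D$ is invariant under $W_D$.
\end{lemma}

\begin{proof}
Choose $s_j\in D_j\cap T$. Let $\Omega$ be the set of roots of $U_P$ that are not roots of $U_Q$, and let $m_j$ be the number of $\alpha\in\Omega$ with $\alpha(s_j)\ne1$. Passing from $P$ to $Q$ replaces a summand of rank $2g|\Omega|+\sum m_j$ by its dual. Hence $e^Q_D=(-1)^{\sum m_j}e_D^P$.

Now let $w\in W_D$ and $Q=wPw^{-1}$, so that $w(e_D^P)=e_D^Q$. Let $\delta_P(s)$ be the product of the nonzero numbers $1-\alpha(s)$, for $\alpha$ a root of $U_P$. It is $W_L$-invariant and $w$ fixes $D_j$, so $\delta_Q(s_j)=\delta_P(w^{-1}s_j)=\delta_P(s_j)$. On the other hand
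\[
\delta_P(s_j)/\delta_Q(s_j)=(-1)^{m_j}\nu(s_j),\qquad \nu(s)=\prod_{\alpha\in\Omega}\alpha(s).
\]
The character $\nu$ extends to $L$, as the determinant of $\fu_P/(\fu_P\cap\fu_Q)$. If $D$ is resonant, then $s_1\cdots s_k\in L'$ and $\prod_j\nu(s_j)=1$. Thus $\sum m_j$ is even.
\end{proof}

\subsection{Equivariant homology}

For a linear algebraic group $K$ acting on a variety $V$, let $H^K_*(V)$ be the equivariant Borel--Moore homology \cite{EG,Br}. It is the graded dual of $H_c^*([V/K])\otimes\LL^{\dim K}$, and it is finitely generated over $H^*(BK)$. Each degree is computed on a finite-dimensional approximation of the Borel construction. Hence proper push-forwards, smooth pull-backs, refined Gysin maps and the action of $H^*(BK)$ respect mixed Hodge structures, up to the usual twists. We write $M\{n\}$ for the tensor product of $M$ with the dual of $\LL^n$.

Put $\ft=X_*(T)\otimes\Q$ and $S=H^*(BT)=\Q[\ft]$. Let $\fp_L\subset S$ be the ideal of $\fa_L$, and put $\fq_L=\fp_L\cap S^W$. The subring $S_L=H^*(B(L/L'))$ of $S$ maps isomorphically to $S/\fp_L$. We use three standard facts.

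\begin{enumerate}
\item[(E1)] If $L$ acts on $V$, then $H^T_*(V)=S\otimes_{S^{W_L}}H^L_*(V)$. If $B$ acts on $V$, then $H^B_*(V)=H^T_*(V)$.
\item[(E2)] If a closed $T$-stable subset $V'\subseteq V$ contains $V^{A_L}$, then $H^T_*(V')\to H^T_*(V)$ becomes an isomorphism after localization at $\fp_L$.
\item[(E3)] If $A_L$ acts trivially and $T/A_L$ has finite stabilizers, then $H_*^T(V)=H_*^{T/A_L}(V)\otimes S_L$, and the first factor is finite-dimensional. This module has no associated prime other than $\fp_L$.
\end{enumerate}
Fact (E3) also holds, over $\C$, with coefficients in a $T/A_L$-equivariant local system.

\begin{definition}
An element of an $S^W$-module is \emph{primitive} if it is killed by a power of $\fq_G$. In an $S$-module this is the same as being killed by a power of $\fp_G$. We denote by $\cB\subseteq H^G_*(Z)$ the submodule of primitive elements.
\end{definition}

For objects attached to a datum $D$, primitivity refers to $L$. Thus $\cB_D\subseteq H^L_*(Z_D)$ consists of the classes killed by a power of $\fp_L\cap S^{W_L}$.

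\subsection{Springer theory}\label{ss:springer}

Let $\cS$ be the direct image of the constant sheaf under
\[
G\times^BB\to G\times T,\qquad [h,b]\mapsto(hbh^{-1},\,b\bmod U),
\]
and let $\cS_s$ be its restriction to $G\times\{s\}$. We recall the following facts \cite{BM,Lu1,Lu2}. They hold for mixed Hodge modules \cite{Sa}.

\begin{enumerate}
\item[(S1)] The map above is small and birational onto its image. Hence $\cS$ is equivariant for the action of $W$ on $T$.
\item[(S2)] Suppose that $H=C_G(s)$ is connected, with Weyl group $W_s$. Then $\cS_s$ is induced from the Springer sheaf of $H$. Its sign-isotypic summand is the constant sheaf on the class of $s$, tensored with $\LL^{\dim U\cap H}$. For $s=1$, no other isotypic summand of the semisimple perverse sheaf $\cS_1[2\dim U]$ contains the skyscraper sheaf at $1$.
\item[(S3)] The ring $S$ acts on $\cS_1$ through the Chern classes of line bundles on $G/B$. Together with $W$, this gives an action of $S\rtimes W$.
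\end{enumerate}

\subsection{Constructible complexes on a torus}

For a character $\kappa$ of the fundamental group of a torus, let $\cL_\kappa$ be the corresponding complex local system of rank one. The next lemma belongs to the theory of the Mellin transform \cite{GL}. We give a direct proof.

\begin{lemma}\label{lem:torus}
Let $K$ be a bounded constructible complex of $\C$-vector spaces on $\Gm^r$. Suppose that $H^*_c(K\otimes\cL_\kappa)=0$ for all $\kappa$ outside a finite set $\Xi$. Then the cohomology sheaves of $K$ are local systems, with composition factors among the $\cL_\kappa^{-1}$, $\kappa\in\Xi$. In particular $K=0$ if $\Xi$ is empty.
\end{lemma}

\begin{proof}
The statement on composition factors follows from local constancy. Indeed, suppose that $\cL_\kappa^{-1}$ occurs in $\cH^i(K)$, with $i$ maximal. The fundamental group is abelian, so $H^{2r}_c(\cH^i(K)\otimes\cL_\kappa)\ne0$, while $\cH^j(K)\otimes\cL_\kappa$ has no cohomology for $j>i$. Hence $H_c^{i+2r}(K\otimes\cL_\kappa)\neq0$.

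We prove local constancy by induction on $r$, the case $r=0$ being clear. Let $r=1$. For a perverse sheaf $P$, Artin vanishing gives $H^i_c(P\otimes\cL_\kappa)=0$ for $i<0$. The group $H^1_c(P\otimes\cL_\kappa)$ is dual to $\operatorname{Hom}(\cL_\kappa[1],\mathbb DP)$, so it vanishes for almost all $\kappa$. For such $\kappa$ the perverse spectral sequence of $K$ degenerates, and so every perverse cohomology sheaf of $K$ has Euler characteristic zero. On $\Gm$ this number is the sum of the dimensions of the vanishing cycles. Thus these sheaves are shifted local systems.

Let $r>1$, and let $\pi:\Gm^r\to\Gm^{r-1}$ forget one coordinate. Let $\kappa_1$ be a character of the forgotten factor which is not the restriction of an element of $\Xi$. By induction $R\pi_!(K\otimes\cL_{\kappa_1})=0$. By base change and the case $r=1$, each sheaf $\cF=\cH^i(K)$ is locally constant on the fibres of $\pi$. So $\cF$ is locally constant along every coordinate curve.

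Suppose that the closed subvariety $E$ where $\cF$ is not locally constant is nonempty. Choose a smooth point $x\in E$ near which $\cF|_E$ is locally constant. On a small connected neighbourhood $O$ of $x$, there is a map from the constant sheaf $\cF_x$ to $\cF$ which is the identity at $x$ and an isomorphism along $O\cap E$. Some coordinate curve through $x$ is not contained in $E$, so the map is an isomorphism at a point of $O\setminus E$. This set is connected, so the map is an isomorphism on all of $O$. This contradicts $x\in E$.
\end{proof}

\section{Representations with a flag}\label{sec:flag}

Put $Y=\Phi^{-1}(B)$, and let $f:Y\to T$ be $\Phi$ followed by $B\to T$. The map $f$ is $B$-invariant, takes values in $T_\cC$, and has fibres $Y_s=\Phi^{-1}(sU)$. In this section we stratify $Y$ by Levi data and describe its equivariant homology.

\subsection{The instability stratification}

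Fix a $W$-invariant rational scalar product on $\ft$. For $\theta\in\ft$, let $\theta_L$ be its orthogonal projection to $\fa_L$. Choose $\theta$ strictly dominant and orthogonal to $\fa_G$, such that
\begin{equation}\label{eq:theta}
\alpha(\theta_L)\ne0\quad\text{for every $L$ and every root $\alpha$ that is not a root of $L$.}
\end{equation}
This excludes finitely many hyperplanes. The element $\theta-\theta_L$ has the same properties for $L$, and we use it for all data with Levi subgroup $L$. These choices are transitive for inclusions of Levi subgroups.

A multiple of $\theta$ defines an ample $G$-linearized line bundle on $X\times G/B$, which is projective over the affine variety $X$. We identify $G$-stable subsets of $X\times G/B$ with $B$-stable subsets of $X$, and write $X^{ss}\subseteq X$ for the semistable locus. By the Hilbert--Mumford criterion, $x\in X^{ss}$ if and only if $(\theta,\lambda)\le0$ whenever $\lambda\in X_*(T)$ and a $B$-conjugate of $x$ lies in $X^{P_\lambda}$. Here $P_\lambda$ is the parabolic subgroup defined by $\lambda$.

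Suppose that equality holds for a semistable $x$, and let $L$ be the centralizer of $\lambda$. The inequality holds on a neighbourhood of $\lambda$ in $\fa_L$, so $\theta_L=0$, and $L=G$ by \eqref{eq:theta}. Hence semistable points are stable for $G/A_G$. The group $B/A_G$ acts properly on $X^{ss}$, with finite stabilizers, and the geometric quotient is projective over $X\git G$. We put
\[
Y^{ss}=Y\cap X^{ss},\qquad N=Y^{ss}/B,\qquad N_s=Y^{ss}_s/B .
\]

We apply the Hesselink--Kirwan--Ness stratification \cite[\S\S12--13]{Ki} to $X\times G/B$; see \cite[\S2.1]{HL1} for varieties projective over an affine one. A stratum is given, up to conjugacy, by a rational cocharacter $\lambda$ and a component of its fixed locus. This component must contain points that are semistable for the centralizer $L$ of $\lambda$, with respect to the linearization twisted by $-\lambda$. The stratum is induced from $P_\lambda$ by the attracting set of these points.

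Each conjugacy class of such pairs has a unique member with $\lambda\in\ft$ and component of the form $X_D\times LB/B$. The torus $A_L$ acts on the twisted line bundle through $\theta-\lambda$, so the existence of semistable points forces $\lambda=\theta_L$. Allowing empty strata, the theorem therefore reads
\begin{equation}\label{eq:strata}
X=\bigsqcup_D\Theta_D,\qquad \Theta_D\cong B\times^{B\cap P}p^{-1}(X_D^{ss}).
\end{equation}
Here $D$ runs over all Levi data, $P$ is defined by $\theta_L$, and $p:X^P_D\to X_D$. The boundary of $\Theta_D$ lies in strata for which $|\theta_L|$ is strictly larger.

\begin{prop}\label{prop:strata}
There is a smooth $T$-equivariant map $Y\cap\Theta_D\to Y_D^{ss}$ which commutes with $f$ and whose fibres are affine spaces of dimension $n_D$.
\end{prop}

\begin{proof}
Let $U_P^-$ be the radical opposite to $U_P$. By \eqref{eq:strata},
\[
Y\cap\Theta_D\cong(U_P^-\cap B)\times E,\qquad E=Y\cap p^{-1}(X_D^{ss}).
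\]
Since $B\cap P=B_L(U_P\cap B)$, the map $p$ sends $E$ to $Y_D^{ss}$ and preserves $f$. For $x\in Y_D^{ss}$, consider
\[
\psi_x:p^{-1}(x)\to U_P/(U_P\cap B),\qquad y\mapsto\Phi(x)^{-1}\Phi(y).
\]
The fibre of $E$ over $x$ is the preimage of the base point.

A multiple of $\theta_L$ gives an action of $\Gm$ which contracts $p^{-1}(x)$ to $x$ and for which $\psi_x$ is equivariant. Take the positive weight part of \eqref{eq:diff}. It shows that $d\Phi_x$ maps the tangent space of $p^{-1}(x)$ onto the annihilator of $\fg_x\cap\fu_P^-$ in $\fu_P$. The annihilator of $\fu_P\cap\fb$ in $\fu_P^-$ is $\fu_P^-\cap\fb$. So the cokernel of $d\psi_x$ at $x$ is dual to $\fg_x\cap\fu_P^-\cap\fb$. This space is zero, because by \eqref{eq:strata} the stabilizer of $x$ in $B$ lies in $P$.

Thus $\psi_x$ is smooth at $x$, and by contraction it is smooth everywhere. The preimage of the base point is a smooth affine variety contracted to $x$, hence an affine space. Its dimension is $n_D-\dim(U_P^-\cap B)$. Finally, the $\psi_x$ form a morphism of smooth $Y_D^{ss}$-schemes which is smooth on fibres, so $E\to Y_D^{ss}$ is smooth.
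\end{proof}

\subsection{Homology of the strata}

\begin{lemma}\label{lem:hom}
Let $M$ be an $S$-module killed by a power of $\fp_L$. Let $M_1$ be an $S$-module whose associated primes are all of the form $\fp_{L_1}$ with $|\theta_{L_1}|>|\theta_L|$. Then $\operatorname{Hom}_S(M,M_1)=0$.
\end{lemma}

\begin{proof}
A nonzero image would have an associated prime $\fp_{L_1}\supseteq\fp_L$. Then $\fa_{L_1}\subseteq\fa_L$, and so $|\theta_{L_1}|\le|\theta_L|$.
\end{proof}

For a character $\chi:X_*(T)\to\C^*$, let $H^T_*(Y,\chi)$ be defined like $H^T_*(Y)$, from compactly supported cohomology with coefficients in $f^*\cL_\chi$. Put $\mathsf P(V)=\sum_i\dim H_i^T(V)z^i$, and define $\mathsf P(V,\chi)$ in the same way.

\begin{prop}\label{prop:perfect}
For all $s$ and $\chi$,
\[
\mathsf P(Y_s)=\sum_Dz^{2n_D}\mathsf P(Y^{ss}_{D,s}),\qquad
\mathsf P(Y,\chi)=\sum_Dz^{2n_D}\mathsf P(Y^{ss}_D,\chi).
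\]
The restriction $H^T_*(Y_s)\to H^T_*(Y_s^{ss})$ is injective on primitive elements.
\end{prop}

\begin{proof}
Let $Y_s^{\ge r}$ and $Y_s^{>r}$ be the closed unions of the strata with $|\theta_L|\ge r$ and $|\theta_L|>r$. By Proposition \ref{prop:strata} there is a long exact sequence of $S$-modules
\[
\dots\to H^T_*(Y_s^{>r})\to H^T_*(Y_s^{\ge r})\to\bigoplus_{|\theta_{L_D}|=r}H^T_*(Y^{ss}_{D,s})\{n_D\}\xrightarrow{\ \partial\ }H^T_{*-1}(Y_s^{>r})\to\cdots
\]
By (E3), the summand indexed by $D$ has no associated prime other than $\fp_{L_D}$. Assume, by descending induction on $r$, that the associated primes of $H^T_*(Y_s^{>r})$ are among the $\fp_L$ with $|\theta_L|>r$. Lemma \ref{lem:hom} gives $\partial=0$, and the induction continues. This proves the first identity, and the second is proved in the same way.

The kernel of the restriction is $H^T_*(Y_s^{>0})$. None of its associated primes contains $\fp_G$, so it has no nonzero primitive element.
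\end{proof}

\section{The local system of generic cohomology}\label{sec:locsys}

The map $f:N\to T_\cC$ is not proper, so the cohomology of its fibres could a priori jump. In this section we show that it does not.

\subsection{Twisted homology and Levi subgroups}

Let $W_\chi$ be the stabilizer of $\chi$ in $W$.

\begin{lemma}\label{lem:bend}
Let $P\supseteq B$ have Levi factor $L$, and suppose that $W_\chi\subseteq W_L$. Then
\[
H^*_c(Y\setminus X^P,f^*\cL_\chi)=0 .
\]
\end{lemma}

\begin{proof}
Write $\Phi(x)=g_1\cdots g_m$, where $m=4g+k$ and the letters $g_i$ are $a_1,b_1,a_1^{-1},b_1^{-1},\dots,x_k$. To $x\in Y$ attach the flags
\[
F_i=g_{i+1}\cdots g_mB\in G/B,\qquad 0\le i\le m .
\]
Then $F_0=F_m=B$, and $x\in X^P$ if and only if all the $F_i$ have the same image in $G/P$. Let $J$ be a fibre of $x\mapsto(F_i)$ with $H_c^*(J,f^*\cL_\chi)\ne0$. It is enough to show that its flags have the same image in $G/P$.

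The fibre $J$ is defined in $X$ by the conditions $g_iF_i=F_{i-1}$. Choose lifts $\tilde F_i\in G/U$ with $\tilde F_0=\tilde F_m=U$. Define $\sigma_i:J\to T$ by $g_i\tilde F_i=\tilde F_{i-1}\sigma_i$. Then $f=\sigma_1\cdots\sigma_m$ on $J$.

To each entry of $x$ we attach a pair of flags $(F,F')$. For $g_i=x_j$ it is $(F_i,F_{i-1})$. For an entry $a$ of $G^{2g}$, with $g_i=a$ and $g_l=a^{-1}$, it is $(F_i,F_{l-1})$. Write $(F,F')=(hB,hwB)$ with $h\in G$ and $w\in W$. For $y\in T$, the element $\hat y=hyh^{-1}$ multiplies the lift of $F$ by $y$ and the lift of $F'$ by $w^{-1}(y)$. Let $y$ act on $J$ by changing the chosen entry alone:
\[
x_j\mapsto\hat y^{-1}x_j\hat y,\qquad\text{respectively}\qquad a\mapsto a\hat y .
\]
In both cases $f$ is multiplied by $y\,w^{-1}(y)^{-1}$. The pull-back of $f^*\cL_\chi$ under the action map $T\times J\to J$ is thus $\cL_{\chi/w\chi}\boxtimes f^*\cL_\chi$. Pushing forward to $T$, we find that the constant sheaf with fibre $H^*_c(J,f^*\cL_\chi)$ is isomorphic to its tensor product with $\cL_{\chi/w\chi}$. Hence $w\chi=\chi$. So $w\in W_L$, and $F,F'$ have the same image in $G/P$.

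In the second case $a$ carries $(F_i,F_{l-1})$ to $(F_{i-1},F_l)$, so the latter two flags also have the same image. For a commutator in positions $1,\dots,4$, the pairs of indices obtained are $\{1,2\}$, $\{0,3\}$, $\{2,3\}$ and $\{1,4\}$. They connect $0,\dots,4$. The same holds for the other commutators, and a letter $g_i=x_j$ connects $i-1$ to $i$. So all the flags have the same image in $G/P$.
\end{proof}

\begin{prop}\label{prop:vanish}
If $W_\chi\subseteq W_L$ for some $L\ne G$, then $H^*_c(N,f^*\cL_\chi)=0$.
\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{eq:second}
\mathsf P(Y,\chi)=\sum_{E\,:\,L_E=L}z^{2n_E}\mathsf P(Y_E,\chi).
\end{equation}
Suppose first that $L$ is standard, and let $P=LB$. The vanishing in Lemma \ref{lem:bend} implies its $T$-equivariant version, so we may replace $Y$ by $Y\cap X^P$. As $B=B_LU_P$, this is the disjoint union of the affine bundles $p^{-1}(Y_E)$, which gives \eqref{eq:second}.

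In general let $w$ standardize $L$. By proper base change and (S1), $\mathsf P(Y,\chi)=\mathsf P(Y,w^{-1}\chi)$. Apply the standard case to $L_0$ and $w^{-1}\chi$, and conjugate its right-hand side by $w$. This proves the claim.

Now expand both sides of \eqref{eq:second} by Proposition \ref{prop:perfect}, applied to $G$ on the left and to $L$ on the right:
\[
\sum_{D}z^{2n_D}\mathsf P(Y_D^{ss},\chi)=\sum_{D\,:\,L_D\subseteq L}z^{2n_D}\mathsf P(Y_D^{ss},\chi).
\]
All coefficients are finite and nonnegative, so the terms with $L_D\not\subseteq L$ vanish. In particular $H^T_*(Y^{ss},\chi)=0$. Up to a shift, this module is the tensor product of $S_G$ with the dual of $H^*_c(N,f^*\cL_\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:locsys}}

We may assume $D=(G;\cC)$. Let $s$ be general. Then $Y_{E,s}$ is empty for all proper $E$, so $Y_s^{ss}=Y_s$ by Proposition \ref{prop:strata}. Moreover $U$ acts simply transitively on $sU$ by conjugation. Hence $N_s=\Phi^{-1}(s)/T$, in agreement with \S\ref{ss:results}. We put
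\[
\cV^i=R^if_!\Q,\qquad f:N\to T_\cC .
\]

Identify $T_\cC$ with $T'=T\cap G'$ by a translation. Let $\kappa$ be a character of $X_*(T')$ with $H^*_c(T_\cC,Rf_!\C\otimes\cL_\kappa)\ne0$, and extend it to a character $\chi$ of $X_*(T)$. By Proposition \ref{prop:vanish}, $W_\chi$ lies in no $W_L$ with $L\neq G$. So it fixes no nonzero vector of $X_*(T')$. For $\lambda\in X_*(T')$ we get $\sum_{w\in W_\chi}w\lambda=0$, and therefore $\kappa(\lambda)^{|W_\chi|}=1$.

Thus $\kappa$ lies in the finite set of characters of order dividing $|W|$. For $\GL_n$ every $W_\chi$ is of the form $W_L$, so $W_\chi=W$ and $\kappa$ is trivial. By Lemma \ref{lem:torus}, the $\cV^i$ are local systems with the stated monodromy. Finally, $Rf_!\Q$ underlies a complex of mixed Hodge modules. As its cohomology sheaves are local systems, they are variations of mixed Hodge structure \cite{Sa}. \qed

\medskip
The map $\pi_1(T_D^\circ)\to\pi_1(T_D)$ is surjective. So the $W_D$-equivariant structure on $\cV_D|_{T_D^\circ}$ extends uniquely to $T_D$. By continuity it respects the weight and Hodge filtrations.

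\subsection{Primitive classes}

Let $\cF$ be the graded sheaf on $T_\cC$ formed by the higher direct images with compact support of $\Q$ under $[Y/B]\to T_\cC$. Its stalk at $s$ is
\[
H^*_c([Y_s/B])=H^*_c([X/G],\Phi^*\cS_s).
\]
By (S1), $\cF$ is $W$-equivariant. Over $T_\cC^\circ$ this structure is given by conjugation. In particular the stabilizer $W_s$ acts on $H^T_*(Y_s)$. We call this the \emph{Springer action}.

\begin{prop}\label{prop:prim}
For $s\in T_\cC$, restriction to $Y_s^{ss}$ is a $W_s$-equivariant isomorphism of mixed Hodge structures
\[
H^T_*(Y_s)^{\rm prim}\cong H^T_*(Y_s^{ss})=\cV_s^\vee\otimes S_G\{\dim B/A_G\}.
\]
\end{prop}

\begin{proof}
Define $\cG$ like $\cF$, with $Y^{ss}$ in place of $Y$. Then $\cG=\cV\otimes H^*_c(BA_G)$, which is a local system in each degree. The natural map $\cG\to\cF$ is an isomorphism over $T^\circ_\cC$. With $j:T_\cC^\circ\to T_\cC$ the inclusion, the adjunction map
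\begin{equation}\label{eq:retract}
\cF\to j_*j^*\cF=j_*j^*\cG=\cG
\end{equation}
is an $S$-linear and $W$-equivariant retraction of $\cG\to\cF$. Here $j_*$ is not derived.

Take stalks at $s$ and dualize. We get an $S$-linear, $W_s$-equivariant section of the restriction map. Its image is primitive by (E3). By Proposition \ref{prop:perfect}, restriction is injective on primitive elements. So the section is an isomorphism onto the primitive part, and restriction is its inverse.
\end{proof}

Taking sign-isotypic parts and using (S2), we obtain the following.

\begin{cor}\label{cor:sign}
Let $s\in T_\cC$ have connected centralizer $H$, and let $G\cdot s$ be its class. Then
\[
H^G_*\bigl(\Phi^{-1}(G\cdot s)\bigr)^{\rm prim}\cong(\cV_s^\vee\otimes\sgn)^{W_s}\otimes S_G\{\dim G/A_G-\dim U\cap H\}.
\]
\end{cor}

For a resonant datum $D$ and $s=1$, this reads
\begin{equation}\label{eq:BD}
\cB_D\cong(V_D^\vee\otimes\sgn_L)^{W_L}\otimes S_L\{\dim B_L/A_L\}.
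\end{equation}
We have $W_D=W_L\rtimes\Gamma_D$, where $\Gamma_D$ is the subgroup preserving $B_L$. Representatives of $\Gamma_D$ act by conjugation on $(L,B_L,T,X_D)$. The isomorphism \eqref{eq:BD} is built from (S2) and the map $\cF\to j_*j^*\cF$ of \eqref{eq:retract}. Both are canonical and do not involve $\theta$. Hence \eqref{eq:BD} is $\Gamma_D$-equivariant.

\section{Cohomology of character stacks}\label{sec:main}

We now show that $H^G_*(Z)$ is induced from the primitive classes of Levi subgroups. In this section $W$ acts on $H^T_*(Y_1)$ by the Springer action, and on $H^T_*(Z)$ by conjugation.

\subsection{Parabolic induction}

Let $P\supseteq B$ have Levi factor $L$, and let $\Delta_P\in S^{W_L}$ be the product of the roots of $U_P$. By (E1), $H^L_*(Z)=S^{W_L}\otimes_{S^W}H^G_*(Z)$. Define
\[
\tau_P:H^L_*(Z)\to H^G_*(Z),\qquad a\otimes h\mapsto\Bigl(\sum_{w\in W/W_L}w(a/\Delta_P)\Bigr)h .
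\]
Up to sign, this is push-forward along $G/P$.

Let $L_D=L$. The map $\Phi$ sends $p^{-1}(Z_D)\subseteq X^P_D$ to $U_P$, and the preimage of $1$ is closed in $Z$. Let $i$ be its inclusion, and let $1^!_{U_P}$ be the refined Gysin map of $\{1\}\subset U_P$. Put
\[
J_D=i_*\circ1_{U_P}^!\circ p^*,\qquad I_D=\tau_P\circ J_D:\ H^L_*(Z_D)\{n_D\}\to H^G_*(Z).
\]
The map $I_D$ is an $S^W$-linear morphism of mixed Hodge structures.

The analogue with flags needs no Gysin map, since $p^{-1}(Y_{D,1})$ is closed in $Y_1$. Pull-back and push-forward give
\[
\tilde I_D:H^T_*(Y_{D,1})\{n_D\}\to H^T_*(Y_1).
\]
Finally, using $\Phi:Y_1\to U$, put $\rho=\tau_B\circ1^!_U:H^T_*(Y_1)\to H^G_*(Z)$.

\begin{lemma}\label{lem:rho}
The map $\rho$ is a split surjection of $S^W$-modules. Moreover $\rho\circ w=\sgn(w)\rho$ for $w\in W$, and $\rho\circ\tilde I_D=I_D\circ\rho_D$.
\end{lemma}

\begin{proof}
On classes pushed forward from $Z$, the map $1_U^!$ is multiplication by $\Delta_B$. So the composite $H^G_*(Z)\to H^T_*(Z)\to H^T_*(Y_1)\to H^G_*(Z)$ is multiplication by $|W|$.

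Up to a shift, $H^T_*(Y_1)$ is the equivariant cohomology of $X$ with coefficients in $\Phi^!\mathbb D\cS_1$. The Gysin map of the zero section $G/B\subset G\times^BU$, followed by push-forward along $G/B$, is a morphism of perverse sheaves from $\mathbb D(\cS_1[2\dim U])$ to the skyscraper sheaf at $1$. It induces $\pm\rho$. By (S2) it kills every isotypic summand except the sign one.

For the last identity, factor $\{1\}\subset U$ through $U_P$. The inclusion $U_P\subset U$ is the pull-back of $\{1\}\subset U_L$. Gysin maps commute with proper push-forward and smooth pull-back, so
\[
1_U^!\circ\tilde I_D=(\mathrm{id}_S\otimes J_D)\circ1^!_{U_L},
\]
where we use (E1) for $L$. The map $\mathrm{id}_S\otimes J_D$ commutes with $\tau_{B_L}$, and $\tau_B=\tau_P\circ\tau_{B_L}$.
\end{proof}

For any $L$, let $W(L)$ be the stabilizer of $\fa_L$ in $W$, divided by $W_L$. By (E2), localization gives a map
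\[
r_L:H^G_*(Z)\to H^T_*(Z)_{\fp_L}=\bigoplus_{L_D=L}H^T_*(Z_D)_{\fp_L}.
\]
By (E1) and faithful flatness, $r_L(h)=0$ if and only if $h$ vanishes after localization at $\fq_L$.

\begin{lemma}\label{lem:local}
Let $L$ be standard, $P=LB$ and $b\in\cB_D$. Then
\[
r_L(I_Db)=\sum_{w\in W(L)}w\bigl(b/e_D^P\bigr).
\]
\end{lemma}

\begin{proof}
Let $o:Z_D\to p^{-1}(Z_D)$ be the zero section. Its Gysin map is inverse to $p^*$, and $o^!o_*$ is multiplication by $e_D^P$. By (E2), $e_D^P$ acts invertibly after localization at $\fp_L$, and there $p^*b=o_*(b/e_D^P)$. Since $\Phi\circ o=1$, the class $c=J_Db$ localizes to $\Delta_P\,b/e_D^P$.

The class $c$ is killed by a power of $\fp_L\cap S^{W_L}$, and $\Delta_P\notin\fp_L$. So the ideal of $S^{W_L}$ generated by $\Delta_P$ and the annihilator of $c$ has a zero set of dimension less than $\dim A_L$. It therefore contains an element $\sigma\in S^W\setminus\fq_L$. Thus $\sigma c=\Delta_Pc'$ for a multiple $c'$ of $c$. In $H^T_*(Z)$ we get
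\[
\sigma I_Db=\tau_P(\Delta_Pc')=\sum_{w\in W/W_L}w(c').
\]
The term $w(c')$ is supported on $w\fa_L$, so it vanishes at $\fp_L$ unless $w\in W(L)$. In that case it localizes to $\sigma\,w(b/e_D^P)$.
\end{proof}

\subsection{Main result}

Choose one standard Levi subgroup in each $W$-conjugacy class. Then choose a set $\mathcal R$ of representatives of the $W$-orbits of resonant data, with Levi subgroups among the chosen ones.

\begin{theorem}\label{thm:induction}
The map
\[
\sum I_D:\ \bigoplus_{D\in\mathcal R}\cB_D^{\Gamma_D}\{n_D\}\longrightarrow H^G_*(Z)
\]
is an isomorphism of mixed Hodge structures and of $H^*(BG)$-modules.
\end{theorem}

\begin{proof}
Put $R=H^T_*(Y_1)$ and $\mathsf H=H^G_*(Z)$. For an $S^W$-module, let $F_m$ be the submodule of elements whose support has dimension at most $m$.

\emph{Step I: decomposition of $R$.} Let $L$ be standard and $P=LB$. The closed subset $Y_1\cap X^P=\bigsqcup p^{-1}(Y_{D,1})$ contains $Y_1^{A_L}$. By (E2), the map $\sum_{L_D=L}\tilde I_D$ is an isomorphism after localization at $\fp_L$. By Proposition \ref{prop:prim}, the module
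\[
\bigoplus_{L_D=L}H^T_*(Y_{D,1})^{\rm prim}\{n_D\}
\]
has no associated prime other than $\fp_L$. So it injects into $R$. Call its image $R_L$. For any other $L$, choose $w$ standardizing $L$ and put $R_L=wR_{L_0}$.

By (S3), each $R_L$ is an $S$-submodule with no associated prime other than $\fp_L$. These primes are distinct, so the sum of the $R_L$ is direct. Conjugation by $w$ identifies the varieties $Y_{D,1}$ for $L_0$ with those for $L$. By Proposition \ref{prop:prim}, the Poincar\'e series of $R_L$ is therefore $\sum_{L_D=L}z^{2n_D}\mathsf P(Y^{ss}_{D,1})$. Proposition \ref{prop:perfect} now gives
\[
R=\bigoplus_LR_L,\qquad F_mR=\bigoplus_{\dim A_L\le m}R_L .
\]

\emph{Step II: generation of $\mathsf H$.} By Lemma \ref{lem:rho} we have $F_m\mathsf H=\rho(F_mR)$ and $\rho(R_L)=\rho(R_{L_0})$. The same lemma shows that $\rho_D$ maps the primitive part onto $\cB_D$. Hence
\begin{equation}\label{eq:span}
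F_m\mathsf H=\sum I_D(\cB_D),
\end{equation}
where $D$ runs over the resonant data with $L_D$ standard and $\dim A_{L_D}\le m$. Non-resonant data do not contribute, since their $Z_D$ is empty.

As $\mathsf H$ embeds in $R$, its associated primes are among the $\fq_L$. So an element of $F_m\mathsf H$ lies in $F_{m-1}\mathsf H$ exactly when it is killed by $r_L$ for each chosen $L$ with $\dim A_L=m$. In other words, these maps $r_L$ are jointly injective on $F_m\mathsf H/F_{m-1}\mathsf H$.

\emph{Step III: the graded pieces.} Let $D\in\mathcal R$, with Levi subgroup $L$ and $\dim A_L=m$, and let $b\in\cB_D$. For reasons of support, $I_Db$ is killed by $r_M$ for every other chosen $M$ with $\dim A_M=m$. By Lemma \ref{lem:local}, $r_L(I_Db)$ is $W(L)$-invariant and lies in the summands indexed by the orbit of $D$. It is thus determined by its $D$-component. By Lemma \ref{lem:euler}, this component is
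\[
(e_D^P)^{-1}\sum_{w\in\Gamma_D}w(b).
\]
The module $\cB_D$ injects into its localization, being a summand of $H^T_*(Y_{D,1})^{\rm prim}$. So, modulo $F_{m-1}\mathsf H$, the map $I_D$ factors through the projection onto $\cB_D^{\Gamma_D}$ and is injective there. Different elements of $\mathcal R$ have linearly independent images.

It remains to consider a datum $E=wD$ with standard Levi subgroup, and $b\in\cB_E$. The class $I_Eb$ is $W$-invariant, so $r_L(I_Eb)=w^{-1}r_{L_E}(I_Eb)$. By Lemmas \ref{lem:local} and \ref{lem:euler}, this equals $\pm r_L(I_D(w^{-1}b))$. Hence $I_E(\cB_E)$ and $I_D(\cB_D)$ agree modulo $F_{m-1}\mathsf H$. Together with \eqref{eq:span}, this shows that
\[
\bigoplus_{D\in\mathcal R,\ \dim A_{L_D}=m}\cB_D^{\Gamma_D}\{n_D\}\to F_m\mathsf H/F_{m-1}\mathsf H
\]
is bijective for every $m$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
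The character $\sgn_L$ is trivial on $\Gamma_D$, and $W_L$ acts trivially on $S_L$. So \eqref{eq:BD} gives
\[
\cB_D^{\Gamma_D}\cong(V_D^\vee\otimes S_L\otimes\sgn_L)^{W_D}\{\dim B_L/A_L\}.
\]
Now dualize Theorem \ref{thm:induction}. The dual of $H^G_*(Z)$ is $H^*_c(\cM_\cC)\otimes\LL^{\dim G}$, and the dual of $S_L$ is $\Sym(\fa_L\otimes\LL^{-1})$. The powers of $\LL$ agree with \eqref{eq:main} because
\[
n_D+\dim B_L/A_L-\dim G=\tfrac12(v-d_D).\qedhere
\]
\end{proof}

\section{Dependence on the eigenvalues}

\subsection{Proof of Theorem \ref{thm:indep}}

The primitive part is dual to $\cB$, up to a power of $\LL$. Two operations leave the $G$-variety $Z$ unchanged up to isomorphism. One is to permute the classes, using $x_jx_{j+1}=x_{j+1}(x_{j+1}^{-1}x_jx_{j+1})$. The other is to multiply the $\cC_j$ by central elements with product $1$.

Let $\cV$ be the local system attached to $\cC^-=(\cC_1,\dots,\cC_{k-1})$. Forgetting $x_k$ identifies $Z$ with the variety in Corollary \ref{cor:sign} for $\cC^-$ and $s=s_k^{-1}$. So, for fixed $H_k$, the series of $\cB$ is determined by the representation of $W_s$ on $\Gr^W\cV_s$. This representation is locally constant when $s$ moves in $T_{\cC^-}$ with centralizer $H_k$. Thus the series is unchanged by a small displacement of a single $s_j$ that preserves its centralizer and its coset modulo $G'$.

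A point of the parameter space near $(s_j)$ can be written $(s_jz_jy_j)$, with $z_j\in A_G$ and $y_j\in T\cap G'$ close to $1$. The product of the $z_j$ lies in the finite group $A_G\cap G'$, so it equals $1$. We may therefore drop the $z_j$, and then remove the $y_j$ one at a time. This proves the first assertion.

For $\GL_n$, the local systems $\Gr^W_m\cV^i$ are unipotent. Their socle filtrations are $W$-stable with constant graded pieces. Hence a subgroup of $W$ has isomorphic representations on the fibres at all of its fixed points. We may thus replace one class by any other class with the same multiplicities and the same determinant. Given two tuples with the same multiplicities, we first multiply the classes of one of them by scalars with product $1$, so that all determinants match. We then replace the classes one at a time. \qed

\subsection{Proof of Corollary \ref{cor:GL}}

For $\beta\in\cH$, let $\mathsf B_\beta$ be the primitive part of $H^*_c(\cM_\beta)\otimes\LL^{-v(\beta)/2}$. For a generic tuple the primitive part is the whole cohomology, which is $H^*_c(M_\beta^{\rm gen})\otimes H_c^*(B\Gm)$. By Theorem \ref{thm:indep}, the series of $\mathsf B_\beta$ is therefore $qt^2\,\mathbb W_\beta(q,t)/(qt^2-1)$.

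The $W$-orbits of resonant data for $\cM_\alpha$ correspond to unordered decompositions $\alpha=\beta_1+\dots+\beta_r$ in $\cH$. For such a datum, $Z_D$ is the product of the varieties $Z$ attached to the $\beta_i$. By the K\"unneth formula, $\cB_D$ is the tensor product of their primitive parts. The group $\Gamma_D$ permutes the factors with equal $\beta_i$, with Koszul signs. Moreover
\[
n_D-\dim G+\dim L=\tfrac12\Bigl(v(\alpha)-\sum_iv(\beta_i)\Bigr).
\]
Dualizing Theorem \ref{thm:induction}, we obtain
\[
\Q\oplus\bigoplus_{\alpha\in\cH}H^*_c(\cM_\alpha)\otimes\LL^{-v(\alpha)/2}\cong\Sym\Bigl(\bigoplus_{\beta\in\cH}\mathsf B_\beta\Bigr),
\]
where $\Sym$ is the free graded-commutative algebra. After replacing $t$ by $-t$, the series of such an algebra is the plethystic exponential of the series of its generators. \qed

\section{Ordinary cohomology}

\subsection{Proof of Theorem \ref{thm:ordinary}}

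We have $\cM=[\Phi^{-1}(s)/T]$. We place this stack in a smooth one and use the strata of \S\ref{sec:flag}.

\emph{Step I: the smooth family.} Let $T^{\rm reg}\subseteq T$ be the affine open set where no root takes the value $1$, and put $V=\Phi^{-1}(T^{\rm reg})$. Conjugation shows that $\Phi$ is transverse to $T^{\rm reg}$, so $V$ is smooth and affine. Put $V_D^{ss}=V\cap X_D^{ss}$, and let $P$ be defined by $\theta_L$.

For $s'\in T^{\rm reg}$, the groups $U$ and $U\cap P$ act simply transitively by conjugation on $s'U$ and $s'(U\cap P)$. It follows from \eqref{eq:strata} that $V\cap\Theta_D=V\cap p^{-1}(V_D^{ss})$. This is the attracting set of $V_D^{ss}$ in $V$, so it is smooth and is an affine bundle over $V_D^{ss}$. The normal bundle of $V$ in $X$ is $\fg/\operatorname{Lie}T$. Counting negative weights, we find that $V\cap\Theta_D$ has codimension $n_D-\dim U_P=c_D$ in $V$.

\emph{Step II: restriction to the fibre.} Let $\pi:[V/T]\to V\git T$, and let $Q\subseteq V\git T$ be the closed subset where $\Phi=s$. The Kempf--Ness set of $V$ is proper over $V\git T$. By \cite{Ne}, $V$ deformation retracts onto it along orbit closures, equivariantly for the compact torus. So $R\pi_*\Q$ satisfies base change to $Q$, and
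\[
H^*(\cM)=H^*(Q,R\pi_*\Q|_Q).
\]

Filter $\Q_V$ by local cohomology along the closed unions of strata. By Step I, the graded pieces are the direct images of the constant sheaves on the $V\cap\Theta_D$, tensored with $\LL^{c_D}$. After applying $R\pi_*$, we may replace $V\cap\Theta_D$ by $V_D^{ss}$.

The quotient $V_D^{ss}/T$ is the part of $N_D$ lying over $T^{\rm reg}$. As $N_D$ is proper over $X_D\git L$, this part is proper over $(X_D\git L)\times T^{\rm reg}$. Hence it is proper over the closed subvariety $(V\cap X_D)\git T$ of $V\git T$. By proper base change, the piece indexed by $D$ has cohomology over $Q$ equal to
\begin{equation}\label{eq:pieces}
H^*_T\bigl(V_D^{ss}\cap\Phi^{-1}(s)\bigr)\otimes\LL^{c_D}=H^*(N_{D,s})\otimes S_L\otimes\LL^{c_D}.
\end{equation}
This is zero unless $s\in T_D$.

\emph{Step III: degeneration.} The resulting long exact sequences are sequences of $S$-modules and of mixed Hodge structures. The module \eqref{eq:pieces} has no associated prime other than $\fp_L$. The connecting maps go from it to the cohomology supported on strata with larger $|\theta_L|$. They vanish by Lemma \ref{lem:hom}, exactly as in Proposition \ref{prop:perfect}. So $H(\cM;q,t)$ is the sum of the series of the modules \eqref{eq:pieces}.

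The stabilizer in $L$ of a point of $V_D^{ss}\cap\Phi^{-1}(s)$ lies in $T$, and so it is finite modulo $A_L$. By \eqref{eq:diff} for $L$, the variety $N_{D,s}$ is empty or an orbifold of dimension $d_D$. Its compactly supported cohomology is the fibre of $\cV_D$ at $s$. Poincar\'e duality and Theorem \ref{thm:locsys} give $H(N_{D,s};q,t)=H(N_{D,s_D};q,t)$. \qed

\section{Two examples}

\subsection{The closed torus for $\SL_2$}

Take $G=\SL_2$, $g=1$ and $k=0$, so that $v=0$. The generic variety $N_s$ is the cubic surface
\[
x^2+y^2+z^2-xyz-2=\operatorname{tr}s .
\]
At $s=1$ it acquires four nodes. The nontrivial element of $W$ acts by the product of the four Picard--Lefschetz reflections. The sign part of $H_c^*(N_s)$ is thus spanned by the vanishing cycles and has series $4qt^2$. For $L=T$ we have $V_D=H^*_c(T^2)$. Formula \eqref{eq:series} gives
\[
H_c(\cM;q,t)=4+\frac12\left(\frac{(qt^2+t)^2}{qt^2-1}+\frac{(qt^2-t)^2}{qt^2+1}\right).
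\]
At $t=-1$ this is $q+4$, the number of conjugacy classes of $\SL_2(\mathbb F_q)$ for odd $q$, as it should be.

\subsection{The projective line with four punctures}

Take $G=\GL_2$, $g=0$ and four classes with eigenvalues $\lambda_j^{\pm1}$, where $\lambda_j\neq\pm1$. Let $2r$ be the number of sign vectors $\epsilon$ with $\prod\lambda_j^{\epsilon_j}=1$. The generic character variety is a cubic surface with $H_c=q^2t^4+4qt^2+t^2$. Corollary \ref{cor:GL} and Theorem \ref{thm:ordinary} give
\begin{align*}
H_c(\cM_\cC;q,t)&=\frac{q^2t^4+4qt^2+t^2}{qt^2-1}+\frac{r\,q^2t^4}{(qt^2-1)^2},\\
H(\cM_\cC;q,t)&=\frac{1+4qt^2+q^2t^2}{1-qt^2}+\frac{r\,q^2t^4}{(1-qt^2)^2}.
\end{align*}
For $r=1$, the first formula is the one computed directly in \cite[\S8]{Sc}.

\end{document}
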